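\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\calO}{\mathcal O}
\newcommand{\calS}{\mathcal S}
\newcommand{\calL}{\mathcal L}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\epsilon}
\newcommand{\Gad}{G_{\mathrm{ad}}}
\newcommand{\bb}[1]{\mathbf{#1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Bruhat cells and the De Concini-Kac-Procesi conjecture]
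{On Bruhat cells and the failure of the De~Concini-Kac-Procesi conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The De Concini-Kac-Procesi conjecture predicts that a simple module of a quantum group at a root of unity of odd order $\ell$, lying over a conjugacy class $C$, has dimension divisible by $\ell^{\dim C/2}$. We show that it is false in types $F_4$, $E_6$, $E_7$, $E_8$ whenever $\ell$ is divisible by a bad prime. Exactly eleven unipotent classes can violate it, and whenever one does, we find the least dimension of a module over it. The missing factor is read off from a Bruhat cell that meets $C$. For arbitrary classes we prove the divisibility up to a factor $3$ in types $F_4$, $E_6$, $E_7$ and $45$ in type $E_8$, and these constants are optimal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The conjecture and the results}\label{subsec-results}

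Let $G$ be a simply connected simple algebraic group over $\C$ with Lie algebra $\g$. Let $\ell>1$ be an odd integer, prime to $3$ if $G$ is of type $G_2$, and let $U_\eps$ be the simply connected De Concini-Kac quantum group of $\g$ at a primitive $\ell$-th root of unity $\eps$. In \cite{DKP1}, C. De Concini, V. Kac and C. Procesi attached to each simple $U_\eps$-module $V$ a conjugacy class $C$ of $G$. One says that $V$ lies over $C$. They conjectured that
\begin{equation}\label{eq-DKP}
\ell^{\,d_C}\ \text{ divides }\ \dim V, \qquad\text{where } d_C=\tfrac12\dim C.
\end{equation}
This is the quantum counterpart of the Kac-Weisfeiler conjecture.

The conjecture has been one of the main reasons to study how conjugacy classes meet Bruhat cells. After the regular case \cite{DKP2}, N. Cantarini, G. Carnovale and M. Costantini \cite{CCC} treated spherical classes by means of the cell whose intersection with $C$ is dense in $C$. That cell was then studied for all classes by K. Y. Chan, J.-H. Lu and S. K.-M. To \cite{CLT}. Arguments for arbitrary $C$ were given by K. Kremnizer \cite{Kr}, using localization, and by A. Sevostyanov \cite{S1,S2}, using transversal slices inside Bruhat cells. Both involve denominators and so call for arithmetic restrictions on $\ell$. Much of the literature assumes that $\ell$ is good, that is, prime to the bad primes of $G$; see also \cite{CS}, which discusses other isogeny types. The conjecture itself was made without this assumption, and we know of no earlier counterexample for $U_\eps$.

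Our first result, Corollary~\ref{co-false}, is that \eqref{eq-DKP} is false for \emph{every} $\ell$ that is not good. For example, in type $F_4$ with $\ell=3$ there is a simple module of dimension $3^{17}$ over a class of dimension $36$. In type $E_8$, for every odd multiple $\ell$ of $5$, there is one of dimension $\ell^{100}/5$ over a class of dimension $200$.

In the second part of the paper we find what replaces \eqref{eq-DKP}. For a unipotent class $C$, let $e_C$ be given by Table~\ref{ta-classes}, and let $e_C=1$ if $C$ is not listed there.

\begin{table}[ht]
\[
\begin{array}{c|c|c|c|c}
G & C & \dim C & e_C & \Psi(C)\\ \hline
F_4 & \tilde A_2+A_1 & 36 & 3 & A_2+\tilde A_2\\ \hline
E_6 & 2A_2+A_1 & 54 & 3 & 3A_2\\ \hline
E_7 & 2A_2+A_1 & 90 & 3 & 3A_2\\
    & A_5+A_1 & 108 & 3 & A_5+A_2\\ \hline
E_8 & 2A_2+A_1 & 162 & 3 & 3A_2\\
    & 2A_2+2A_1 & 168 & 9 & 4A_2\\
    & A_4+A_3 & 200 & 5 & 2A_4\\
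    & A_5+A_1 & 202 & 3 & A_5+A_2+A_1\\
    & E_6(a_3)+A_1 & 204 & 3 & E_6(a_2)+A_2\\
    & E_8(b_6) & 220 & 3 & A_8\\
    & E_6+A_1 & 222 & 3 & E_6+A_2
\end{array}
\]
\caption{The unipotent classes with $e_C>1$. The labels of $C$ are those of Bala-Carter, and the labels of $\Psi(C)$ are those of \cite{Car}.}\label{ta-classes}
\end{table}

Theorem~\ref{th-main} states that, for every unipotent class $C$ and every $\ell$,
\[
\ell^{\,d_C}\ \text{ divides }\ e_C\dim V \quad\text{for all $V$ over $C$},
\]
and that if $\gcd(\ell,e_C)>1$, some simple module over $C$ has dimension exactly $\ell^{d_C}/e_C$. So \eqref{eq-DKP} holds for a unipotent class $C$ if and only if $\gcd(\ell,e_C)=1$.

For arbitrary classes, let $e_G=3$ in types $F_4,E_6,E_7$, let $e_G=45$ in type $E_8$, and let $e_G=1$ otherwise. Theorem~\ref{th-all} says that
\[
\ell^{\,d_C}\ \text{ divides }\ e_G\dim V\quad\text{for all $\ell$, $C$ and $V$},
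\]
and that no smaller constant will do. We claim no novelty for the case of good $\ell$, which comes along with the proof. We do not determine the missing factor for each non-unipotent class separately.

Table~\ref{ta-classes} is explained by Bruhat cells. By studying the intersections $C\cap BwB$, G. Lusztig \cite{L1,L2} attached to each unipotent class $C$ a conjugacy class $\Psi(C)$ of the Weyl group. Let $\Lambda$ and $Q$ be the weight and root lattices, and let $w\in\Psi(C)$. Outside type $G_2$, the number $e_C^2$ is the odd part of the order of the torsion subgroup of $Q/(1-w)\Lambda$. We show in $\S$\ref{sec-mult} that any failure of \eqref{eq-DKP} at a prime $p$ is bounded by the non-reducedness of a centralizer in characteristic $p$, and in $\S$\ref{sec-bruhat} that the cell $BwB$ bounds the latter.

The counterexamples, in $\S$\ref{sec-modules} and $\S$\ref{sec-examples}, do not depend on those two sections. They come from highest weight modules at generic $q$ attached to an element $\sigma\in G$ of order $p$ whose centralizer is not a Levi subgroup. When $p$ divides $\ell$ one has $\sigma^\ell=1$, so at $q=\eps$ such a module is supported on unipotent elements. A Hilbert series computation shows that its fibers are too small.

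Several ideas are borrowed. Highest weight modules attached to non-Levi centralizers were studied by A. Mudrov \cite{Mu}. We compute their characters with the quantum Darboux-Weinstein splitting used by I. Losev \cite{Lo}. The reduction modulo $p$ in $\S$\ref{sec-mult} is in the spirit of the modular arguments of A. Premet and S. Skryabin \cite{PS} and A. Tikaradze \cite{Ti}. The geometry in $\S$\ref{subsec-good} is that of the slices in \cite{S2,HL,Du}.

\subsection{Notation}

Fix opposite Borel subgroups $B=HN$ and $B^-=HN^-$, and put $G^0=N^-HN$. We write $W$, $\Delta$, $\Delta^+$, $\alpha_i$, $\varpi_i$ and $\rho$ for the Weyl group, the roots, the positive roots, the simple roots in Bourbaki's numbering, the fundamental weights, and the half sum of $\Delta^+$. The length of $w\in W$ is $l(w)$. We identify $\h=\operatorname{Lie}H$ with $\h^*$ by the invariant form with $(\alpha,\alpha)=2$ for short roots. The integers $d_\beta=(\beta,\beta)/2$ are then prime to $\ell$. The adjoint group $\Gad$ acts on $G$ by conjugation.

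For $\sigma\in H$, the centralizer $G_\sigma$ is connected. Its data are denoted by $\g_\sigma$, $\Delta_\sigma$, $W_\sigma$, $\rho_\sigma$, and $W_\sigma$ is the stabilizer of $\sigma$ in $W$. For $\xi\in\h^*$, let $M_\sigma(\xi)$ and $L_\sigma(\xi)$ be the Verma module and the simple module of $\g_\sigma$ with highest weight $\xi-\rho_\sigma$. For a standard parabolic subgroup $P=LN_P$, put $N_L=N\cap L$ and $\n_P=\operatorname{Lie}N_P$. Our constructions also apply to the derived group of $L$, with the restricted form.

\section{The algebras $U_g$ and the modules $X(\sigma,\lambda)$}\label{sec-modules}

\subsection{The algebras $U_g$}

Let $E_i,F_i,K_\mu$ $(\mu\in\Lambda)$ be the generators of the quantum group over $\C(q)$, with the conventions of \cite{J2}, and let $K_i=K_{\alpha_i}$. A reduced expression for the longest element of $W$ gives root vectors $E_\beta,F_\beta$ for $\beta\in\Delta^+$. Put
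\[
x_\beta=(q^{d_\beta}-q^{-d_\beta})E_\beta,\qquad y_\beta=(q^{d_\beta}-q^{-d_\beta})F_\beta K_\beta .
\]
Let $\U$ be the free $\Z[q^{\pm1}]$-module spanned by the ordered monomials $\prod y_\beta^{a_\beta}\,K_{2\mu}\prod x_\beta^{b_\beta}$ with $\mu\in\Lambda$. It is graded by $Q$. For $\xi\in\C^*$ let $\U_\xi$ be its specialization over $\C$ at $q=\xi$. Let $\A$ be the local ring of $\C[q]$ at $\eps$, and let $\U_\A=\U\otimes\A$. We collect some known facts.

\begin{proposition}\label{pr-known}
1) $\U$ is a ring, and $\U_1$ is the commutative algebra $\C[G^0]$. Here $K_{-2\mu}$ is the function $n^-tn\mapsto\mu(t)$, and the $x_\beta,y_\beta$ vanish on $H$. The Poisson variety $G^0$ has the dual Poisson-Lie group of $G$ as an \'etale cover, and the dressing action becomes conjugation. In particular, the symplectic leaf through $\sigma\in H$ is open in the class of $\sigma$, and the isotropy Lie algebra at $\sigma$ is isomorphic to $\g_\sigma$.

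2) The elements $x_\beta^\ell,y_\beta^\ell,K_{2\ell\mu}$ generate a central subalgebra $Z\cong\C[G^0]$ of $\U_\eps$. Here $K_{-2\ell\mu}$ is the function $n^-tn\mapsto\mu(t)$. Up to sign, the $x_\beta^\ell$ and the $y_\beta^\ell$ are the coordinates of $n^-$ and of $n$, written as ordered products of elements of Chevalley root subgroups.

3) For $g\in G^0$, let $U_g$ be the fiber of $\U_\eps$ at $g$. Up to isomorphism, the algebra $U_g$ depends only on the conjugacy class of $g$.

4) Lusztig's divided power form has an adjoint action on $\U_\eps$. On $Z$, the operators $\ad E_i^{(\ell)}$ and $\ad F_i^{(\ell)}$ are the Chevalley generators $e_i,f_i$ of $\g$ acting by conjugation. The locally finite part $\U_\eps^{\mathrm{fin}}$ is a subalgebra containing $\C[G]$, and $\U_\eps=\U_\eps^{\mathrm{fin}}[\delta^{-1}]$, where $\delta=K_{-2\ell\rho}\in\C[G]$.
\end{proposition}

For 1), see \cite[\S12]{DP} and \cite{LW}, and \cite[\S5]{HLe} for integer coefficients. For 2) and 3), see \cite{DK1,DKP1}. For 4), see \cite{DKP1}, \cite[\S3.2]{BK} and \cite[\S6]{Ta}, and \cite{LTV} for a twisted variant. The isomorphism in 2) comes from the invariant pairing of \cite[6.20]{J2} and the quantum Frobenius map, so it does not depend on the reduced expression.

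Since $\ell$ is odd, $U_\eps$ is obtained from $\U_\eps$ by adjoining the central square roots $K_{\ell\mu}$ of the $K_{2\ell\mu}$. So every simple $U_\eps$-module restricts to a simple module of some $U_g$, and every simple $U_g$-module arises in this way. By a \emph{module over $C$} we mean a finite dimensional $U_g$-module with $g\in C\cap G^0$.

For $u\in\U_\A$, put
\[
\partial_i^+u=E_i^{(\ell)}u-K_i^\ell uK_i^{-\ell}E_i^{(\ell)},\qquad
\partial_i^-u=\bigl(F_i^{(\ell)}u-uF_i^{(\ell)}\bigr)K_i^\ell .
\]

\begin{lemma}\label{le-der}
The operators $\partial_i^\pm$ preserve $\U_\A$ and induce derivations of $\U_\eps$. A two-sided ideal $I$ of $\U_\eps$ that is stable under them is stable under $\ad E_i^{(\ell)}$ and $\ad F_i^{(\ell)}$, and these agree with $\partial_i^+$ and $\partial_i^-$ on the center of $\U_\eps/I$.
\end{lemma}

\begin{proof}
The elements $E_i^\ell$, $F_i^\ell$, $K_i^\ell$ are central at $q=\eps$, where the quantum factorial of $\ell$ has a simple zero. This gives the first statement. By \cite[4.18]{J2}, the difference $\ad E_i^{(\ell)}-\partial_i^+$ has the form $u\mapsto\sum_j a_jub_j$ with $a_j,b_j\in U_\eps$. Moving a central factor $K_i^\ell$ if necessary, we may take $a_j,b_j\in\U_\eps$. Setting $u=1$ gives $\sum a_jb_j=0$. The same holds for $F_i$, and the second statement follows.
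\end{proof}

\subsection{The character of $X(\sigma,\lambda)$}

For $\sigma\in H$ and $\lambda\in\frac12Q$, let $X(\sigma,\lambda)$ be the simple module of $\U\otimes\C(q)$ generated by a vector $v$ with
\[
x_\beta v=0,\qquad K_{-2\mu}v=\mu(\sigma)\,q^{-2(\mu,\lambda-\rho)}v .
\]
We grade it by $Q$, with $v$ in degree $0$.

\begin{proposition}\label{pr-char}
One has
\[
\ch X(\sigma,\lambda)=e^{\rho_\sigma-\lambda}\,\ch L_\sigma(\lambda)\prod_{\beta\in\Delta^+\setminus\Delta_\sigma}(1-e^{-\beta})^{-1}.
\]
\end{proposition}

\begin{proof}
Put $q=e^h$. Let $\hat\U$ be the completion of $\U\otimes_\Z\C$ at the maximal ideal defined by $q=1$ and the point $\sigma$. The ordered monomials in $h$, $y_\beta$, $K_{-2\varpi_i}-\varpi_i(\sigma)$, $x_\beta$ form a topological basis: if $h$ has order $2$ and the other generators have order $1$, then reordering never lowers the order. So $\hat\U$ is a flat $H$-equivariant deformation of the completed local ring of $G^0$ at $\sigma$.

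\emph{Step 1. Splitting off a Weyl algebra.} Let $\beta\in\Delta^+\setminus\Delta_\sigma$. By 1) of Proposition~\ref{pr-known}, $h^{-1}[x_\beta,\cdot\,]$ is, modulo $h$, a formal vector field that does not vanish at $\sigma$. It is therefore surjective on $\hat\U/h\hat\U$, and hence on $\hat\U$. So $[x_\beta,b]=h$ for some $b$ of weight $-\beta$. As usual, $\hat\U$ is then the completed tensor product of the formal Weyl algebra on $x_\beta,b$ and its centralizer (cf.\ \cite[\S3]{Lo}). Repeating this in the centralizer gives
\[
\hat\U=\mathbb W\,\hat\otimes_{\C[[h]]}\,\calS .
\]
Here $\mathbb W$ is a formal Weyl algebra on generators $a_\beta,b_\beta$ of weights $\beta,-\beta$, for $\beta\in\Delta^+\setminus\Delta_\sigma$, with $[a_\beta,b_\beta]=h$. The algebra $\calS$ is a flat deformation of the ring of functions on a formal transversal to the leaf.

\emph{Step 2. The structure of $\calS$.} Let $\mathfrak s$ be the maximal ideal of $\calS$. The transversal Poisson bracket vanishes at the origin, so $[\mathfrak s,\mathfrak s]\subset h\mathfrak s$. Thus $\calL=h^{-1}\mathfrak s$ is a Lie algebra, and the subspaces $\calL_k=h^{-1}\mathfrak s^k$ satisfy $[\calL_j,\calL_k]\subset\calL_{j+k-1}$. The quotient $\bar\calL=\calL/(\C+\calL_2)$ is the isotropy Lie algebra at $\sigma$, so it is reductive.

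Define $\tau_\mu\in h^{-1}\hat\U$ by $K_{-2\mu}=\mu(\sigma)q^{-2\tau_\mu}$, extend linearly to $\mu\in\h$, and put
\[
\tau'_\mu=\tau_\mu+h^{-1}\textstyle\sum_\beta(\mu,\beta)\,b_\beta a_\beta .
\]
Then $\tau'_\mu$ commutes with $\mathbb W$, so it lies in $\calL$. Also $[\tau'_\mu,u]=(\mu,\gamma)u$ for $u\in\calS$ of weight $\gamma$. The $\tau'_\mu$ therefore span a Cartan subalgebra of $\bar\calL$ with root system $\Delta_\sigma$, and $[\bar\calL,\bar\calL]$ is $H$-equivariantly isomorphic to $[\g_\sigma,\g_\sigma]$.

By \cite{Mo} we can choose $H$-stable Levi subalgebras in the finite dimensional Lie algebras $\calL/\calL_k$, each inside the preimage of the previous one. In the limit we get an $H$-equivariant homomorphism $\iota:[\g_\sigma,\g_\sigma]\to\calL$. Extend it to $\g_\sigma$ by $\iota(\mu)=\tau'_\mu+(\mu,\rho)$ for $\mu\perp\Delta_\sigma$. These elements are central, because the weights of $\calS$ lie in $\Z\Delta_\sigma$. The map $h\iota$ identifies $\calS$ with the completed Rees algebra of $U(\g_\sigma)$, since it does so modulo $h$ and $\calS$ is flat. Finally,
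\[
c_\mu=\tau'_\mu-\iota(\mu)-(\mu,\rho_\sigma-\rho)\qquad(\mu\in\h)
\]
commutes with $\iota(\g_\sigma)$, hence is central, and it vanishes for $\mu\perp\Delta_\sigma$.

\emph{Step 3. Modules.} Let $h=\hbar^2$. For a highest weight $\g_\sigma$-module $E$, put
\[
\mathcal F(E)=\C[z_\beta:\beta\in\Delta^+\setminus\Delta_\sigma]\otimes E\otimes\C((\hbar)),
\]
with $z_\beta$ of weight $-\beta$. Let $a_\beta$ act by $\hbar\,\partial/\partial z_\beta$, let $b_\beta$ act by $\hbar z_\beta$, and let $\iota(\g_\sigma)$ act on $E$. Each weight vector of $\hat\U$ acts by a series that converges $\hbar$-adically on every weight space. So $\mathcal F(E)$ is a module for $\U\otimes\C((\hbar))$.

Its submodules are graded, since the $K_{2\mu}$ separate the weight spaces. They are stable under $a_\beta$, $b_\beta$ and $\iota(\g_\sigma)$, since $\U\otimes_\Z\C$ is dense in $\hat\U$ and subspaces of finite dimensional $\C((\hbar))$-spaces are closed. So $\mathcal F(E)$ is a highest weight module, and it is simple if $E$ is.

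If $E$ has highest weight $\xi-\rho_\sigma$, then $c_\mu$ acts by a scalar $(\mu,c(\xi))$, where $c(\xi)\in(\C\Delta_\sigma)[[h]]$ has coefficients polynomial in $\xi$. On the highest weight vector, $K_{-2\mu}$ acts by $\mu(\sigma)q^{-2(\mu,\,\xi+c(\xi)-\rho)}$. The image of $c_\mu$ in $\bar\calL$ is central, so the constant term $c_0(\xi)$ depends only on the component of $\xi$ orthogonal to $\Delta_\sigma$.

\emph{Step 4. The vanishing of $c$.} Let $\xi$ be regular, dominant and integral for $\Delta_\sigma$, and let $w\in W_\sigma$. Since $M_\sigma(w\xi)\subset M_\sigma(\xi)$, the Harish-Chandra theorem \cite[6.25]{J2} shows that $\sigma q^{-2(w\xi+c(\xi))}$ is the image of $\sigma q^{-2(\xi+c(\xi))}$ under some $w'\in W$. Setting $h=0$ gives $w'\in W_\sigma$, and then
\[
w\xi+c(\xi)=w'(\xi+c(\xi)).
\]
In particular $(w-w')\xi=(w'-1)c_0(\xi)$. For $w'\neq w$ this defines a proper closed subset of $\h^*$, by the last sentence of Step 3. So for a Zariski dense set of $\xi$, the vector $c(\xi)$ is fixed by $W_\sigma$ and hence is $0$. Thus $c=0$.

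It follows that $\mathcal F(L_\sigma(\lambda))$ is the simple module with the same highest weight as $X(\sigma,\lambda)$. Simple highest weight modules stay simple under field extension, so the two have the same character.
\end{proof}

\subsection{Specialization at $q=\eps$}

Let $P=LN_P$ be a standard parabolic subgroup. Let $\eta$ be a cocharacter of the center of $L$ with $\eta(\beta)>0$ for all roots $\beta$ of $N_P$. For an $\eta$-stable subspace $V\subset\n_P$, let $\det(\eta|V)$ be the product of the weights of $\eta$ on $V$.

\begin{proposition}\label{pr-upper}
Let $u$ be a regular unipotent element of $L$, and let $C$ be its class in $G$. Let $\sigma\in H$ with $\sigma^\ell=1$, let $\lambda\in\frac12Q$, and put
\[
\Sigma=\{\alpha\in\Delta_\sigma:\langle\lambda,\alpha^\vee\rangle\in\Z\},\qquad\Sigma^+=\Sigma\cap\Delta^+ .
\]
Assume that $(\lambda,\alpha)>0$ for $\alpha\in\Sigma^+$, that $\Sigma$ contains no root of $L$, and that $|\Sigma^+|=\dim\n_P^u$. Then there is a nonzero module over $C$ of dimension at most
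\begin{equation}\label{eq-upper}
\ell^{\,d_C}\cdot D\cdot\frac{\prod_{\alpha\in\Sigma^+}\eta(\alpha)}{\det(\eta|\n_P^u)},
\qquad\text{where } D=\prod_{\alpha\in\Sigma^+}\frac{(\lambda,\alpha)}{(\rho_\Sigma,\alpha)}
\end{equation}
and $\rho_\Sigma$ is the half sum of $\Sigma^+$.
\end{proposition}

\begin{proof}
Since $\lambda$ is regular and dominant, $\ch L_\sigma(\lambda)$ is the alternating sum of the $\ch M_\sigma(w\lambda)$ over the Weyl group of $\Sigma$ \cite[2.23]{J1}. By Proposition~\ref{pr-char} and Weyl's formula for $\Sigma$,
\begin{equation}\label{eq-chX}
\ch X(\sigma,\lambda)=\chi\cdot\prod_{\alpha\in\Sigma^+}(1-e^{-\alpha})\prod_{\beta\in\Delta^+}(1-e^{-\beta})^{-1},
\end{equation}
where $\chi$ is a sum of $D$ monomials in the $e^{-\alpha}$, $\alpha\in\Sigma^+$, one of which is $1$.

Let $X$ be the specialization at $q=\eps$ of the lattice $\U_\A v\subset X(\sigma,\lambda)$. It has character \eqref{eq-chX} and is finitely generated over $Z$. The $x_\beta^\ell$ act on $X$ by $0$, and the $K_{2\ell\mu}$ act by $1$ because $\sigma^\ell=1$. So $Z$ acts through $\C[N]=\C[y_\beta^\ell]$.

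The support of $X$ is stable under conjugation by $N$. Indeed, $E_i^{(\ell)}av=(\partial_i^+a)v$ for $a\in\U_\A$, so $E_i^{(\ell)}$ acts on $X$. Its commutator with $a\in Z$ is the action of $\partial_i^+a$. Hence the annihilator of $X$ in $Z$ is stable under the $\partial_i^+$, which act on $Z$ as the $e_i$ by Lemma~\ref{le-der} and Proposition~\ref{pr-known}.

Grade $X=\bigoplus_{j\ge0}X^j$ by $-\eta$. The degree zero part of $\C[N]$ is $\C[N/N_P]=\C[N_L]$, and each $X^j$ is finitely generated over it, say of rank $r_j$. The character of $\C[N_L]$ is $\prod(1-e^{-\ell\beta})^{-1}$, taken over the roots of $N_L$. Dividing \eqref{eq-chX} by it and substituting $e^{-\beta}\mapsto z^{\eta(\beta)}$, we get
\begin{equation}\label{eq-hilb}
\sum_jr_jz^j=\ell^{\dim N_L}\,\chi(z)\prod_{\alpha\in\Sigma^+}(1-z^{\eta(\alpha)})\prod_{\beta}(1-z^{\eta(\beta)})^{-1},
\end{equation}
where $\beta$ runs over the roots of $N_P$ and $\chi(1)=D$. We have $r_0>0$, since $\Sigma$ contains no root of $L$.

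We may take $u\in N_L$ outside countably many hypersurfaces, so that the fiber of every $X^j$ at $u$ has dimension $r_j$. The restriction $X(u)$ of $X$ to $uN_P$ is then a graded module with Hilbert series \eqref{eq-hilb}. Its support contains $u$, because $r_0>0$. It therefore contains the orbit $Y\subset uN_P$ of $u$ under conjugation by $N_P$.

The orbit $Y\cong N_P/N_P^u$ is closed and smooth, and $\eta$ contracts it to $u$. So $\C[Y]$ is a polynomial ring with generators of degrees $\ell m$, where $m$ runs over the weights of $\eta$ on $\n_P/\n_P^u$. Let $r\ge1$ be the generic rank of the restriction of $X(u)$ to $Y$. That restriction is a quotient of $X(u)$, and it contains a graded free $\C[Y]$-module of rank $r$. Thus, for some $j_1,\dots,j_r$ and all $0<z<1$,
\[
(z^{j_1}+\dots+z^{j_r})\prod_m(1-z^{\ell m})^{-1}\le\sum_jr_jz^j .
\]
Since $|\Sigma^+|=\dim\n_P^u$, both sides have a pole of order $\dim Y$ at $z=1$. Comparing leading coefficients gives
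\[
r\le\ell^{\dim N_L+\dim Y}\,D\,\frac{\prod_{\alpha\in\Sigma^+}\eta(\alpha)}{\det(\eta|\n_P^u)} .
\]
The centralizer of $u$ in $G$ has dimension $\dim H+2\dim\n_P^u$, so $\dim N_L+\dim Y=d_C$. The fiber of $X$ at a general point of $Y\subset C$ is the required module.
\end{proof}

We shall also use parabolic induction (cf.\ \cite[\S5]{CS}).

\begin{lemma}\label{le-ind}
Let $C'$ be a unipotent class of $[L,L]$, and let $C$ be the class of $G$ induced from it. If the quantum group of $[L,L]$ has a module of dimension $n$ over $C'$, then there is a module of dimension $\ell^{\,d_C-d_{C'}}n$ over $C$.
\end{lemma}

\begin{proof}
Take the module $V$ at a point $u\in C'\cap N_L$, and use a reduced expression adapted to $L$. Let $\mathcal P\subset\U_\eps$ be generated by all $K_{2\mu}$, all $x_\beta$, and the $y_\beta$ for $\beta$ a root of $L$. It acts on $V$, with $K_{2\mu}$ acting through the restriction of $\mu$ and with $x_\beta$ acting by $0$ for the roots $\beta$ of $N_P$. Then $\U_\eps\otimes_{\mathcal P}V$ is free of rank $\ell^{\dim N_P}n$ over $\C[uN_P]$. By \cite{LS}, $uN_P$ meets $C$, and $d_C=d_{C'}+\dim N_P$.
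\end{proof}

\section{The counterexamples}\label{sec-examples}

\subsection{The statement}

\begin{theorem}\label{th-examples}
Let $C$ be one of the following seven classes: $\tilde A_2+A_1$ in $F_4$; $2A_2+A_1$ in $E_6$, $E_7$ or $E_8$; $2A_2+2A_1$, $A_4+A_3$ or $A_5+A_1$ in $E_8$. If $\gcd(\ell,e_C)>1$, then there is a simple module over $C$ of dimension at most $\ell^{d_C}/e_C$.
\end{theorem}

An order $\ell$ as in $\S$\ref{subsec-results} fails to be good only if $3\mid\ell$ in types $F_4,E_6,E_7,E_8$, or $5\mid\ell$ in type $E_8$. So we have the following.

\begin{corollary}\label{co-false}
If $\ell$ is not good, the De Concini-Kac-Procesi conjecture is false for $U_\eps$.
\end{corollary}

\subsection{Proof of Theorem~\ref{th-examples}}

Each of the seven classes contains a regular unipotent element $u$ of a Levi subgroup $L\supset H$ whose type is the label of the class. We choose the positive roots so that $L$ is standard, and we apply Proposition~\ref{pr-upper}.

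For an irreducible $L$-summand $V$ of $\n_P$, let $a(V)$ be the number of its weights that lie in $\Sigma$. Let $b(V)$ be the number of Jordan blocks of $u$ on $V$, and let $\eta(V)$ be the weight of $\eta$ on $V$. In every case $\Sigma$ will contain no root of $L$. The condition $|\Sigma^+|=\dim\n_P^u$ then reads $\sum a(V)=\sum b(V)$, and \eqref{eq-upper} becomes
\begin{equation}\label{eq-ab}
\ell^{\,d_C}\,D\prod_V\eta(V)^{a(V)-b(V)} .
\end{equation}

The numbers $a$ and $b$ are the same for $V$ and its dual, so we write $\bb n$ for either the natural module of $SL_n$ or its dual. A regular unipotent element has Jordan blocks of sizes $5,1$ on $S^2\bb3$ and on $\wedge^2\bb4$, sizes $7,3$ on $\wedge^2\bb5$, sizes $9,5,1$ on $\wedge^2\bb6$, and sizes $10,6,4$ on $\wedge^3\bb6$. All values of $b$ below follow from these by the Clebsch-Gordan rule.

Let $p$ be the prime dividing $e_C$, and let $\zeta=e^{2\pi\sqrt{-1}/p}$. The element $\sigma$ will have order $p$, so that $\sigma^\ell=1$. In Cases 1 to 3 we take $\lambda=\rho_\sigma$. Then $\Sigma=\Delta_\sigma$, $D=1$ and $a(V)=\dim V^\sigma$.

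\emph{Case 1: $\tilde A_2+A_1$ in $F_4$, $2A_2+A_1$ in $E_6$, and $A_4+A_3$ in $E_8$.} Here $L$ is obtained by deleting $\alpha_2$, $\alpha_4$ and $\alpha_5$ respectively. The deleted root has coefficient $p$ in the highest root. So $\n_P=V_1\oplus\dots\oplus V_p$ with $\eta(V_j)=j\,\eta(V_1)$. Let $\sigma=(2\rho^\vee)(\zeta^{(p+1)/2})$, so that $\Sigma$ consists of the roots of height divisible by $p$. The modules $V_j$ and the pairs $(a,b)$ are as follows.
\[
\begin{array}{c|ccccc}
 & V_1&V_2&V_3&V_4&V_5\\ \hline
F_4 & S^2\bb3\otimes\bb2 & S^2\bb3 & \bb2\\
 & (4,3)&(2,2)&(0,1)\\ \hline
E_6 & \bb3\otimes\bb3\otimes\bb2 & \bb3\otimes\bb3 & \bb2\\
 & (6,5)&(3,3)&(0,1)\\ \hline
E_8 & \wedge^2\bb5\otimes\bb4 & \bb5\otimes\wedge^2\bb4 & \bb5\otimes\bb4 & \wedge^2\bb5 & \bb4\\
 & (8,7)&(6,6)&(4,4)&(2,2)&(0,1)
\end{array}
\]
Indeed, heights are equidistributed modulo $p$ on $\bb3$, $S^2\bb3$, $\bb5$ and $\wedge^2\bb5$, so $a(V_j)=\dim V_j/p$ for $j<p$. The roots of $V_p$ have heights $10,11$ in $F_4$ and $E_6$, and $26,\dots,29$ in $E_8$, so $a(V_p)=0$. Thus $\sum a=\sum b$, and the product in \eqref{eq-ab} is $\eta(V_1)/\eta(V_p)=1/p$.

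\emph{Case 2: $2A_2+A_1$ in $E_7$ and $E_8$.} Take the roots of $L$ and the element $\sigma$ as in Case 1, inside the subgroup $E_6$. As an $E_6$-module, $\g/\mathfrak e_6$ is a sum of trivial and $27$-dimensional modules. The latter restrict to $[L,L]$ as
\begin{equation}\label{eq-27}
\bb3\ \oplus\ (\bb3\otimes\bb2)\ \oplus\ (\bb3\otimes\bb3)\ \oplus\ (\bb3\otimes\bb2)\ \oplus\ \bb3 .
\end{equation}
Each summand $V$ of \eqref{eq-27} has $a=b=\dim V/3$, and a trivial summand has $a=b=1$. So $\sum a=\sum b$, and the product is again $1/3$.

\emph{Case 3: $2A_2+2A_1$ in $E_8$.} Under $E_6\times SL_3$, the Lie algebra $\g$ is the sum of $\mathfrak e_6\oplus\mathfrak{sl}_3$, of $\bb{27}\otimes\bb3$, and of the dual of the latter. Let $L$ be generated by the Levi subgroup of $E_6$ from Case 1 and by the upper left $GL_2\subset SL_3$. Let $\sigma$ be the element of Case 1 times $\diag(\zeta,\zeta^2,1)$. The natural module of $SL_3$ splits as $\bb2_y\oplus\bb1_{-2y}$, where subscripts denote weights of the center of $GL_2$.

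By \eqref{eq-27}, only two summands outside $\mathfrak e_6$ have $a\ne b$, up to duality. One is $\bb3\otimes\bb3\otimes\bb2_y$, with $(a,b)=(6,5)$. The other is $\bb2_{3y}\subset\mathfrak{sl}_3$, with $(a,b)=(0,1)$. The connected center of the Levi subgroup of $E_6$ acts trivially on both. So $\sum a=\sum b$, and the product is $\frac13\cdot\frac13$.

\emph{Case 4: $A_5+A_1$ in $E_8$.} Under $SL_6\times SL_3\times SL_2$, the Lie algebra $\g$ is the sum of the Lie algebra of this group, of $\wedge^3\bb6\otimes\bb2$, of $\wedge^2\bb6\otimes\bb3$ and $\bb6\otimes\bb3\otimes\bb2$, and of the duals of the last two. Let $L$ be the image of $SL_6\times GL_2\times GL_1$. Let $y$ be as in Case 3, and let $\pm x$ be the weights of the natural module of $SL_2$. Let $\Sigma$ be the set of roots that are trivial on
\[
\bigl(t,\ \diag(\zeta,\zeta^2,1),\ \diag(\sqrt{-1},-\sqrt{-1})\bigr),
\]
where $t$ is diagonal with the six roots of $z^6+1$ as entries. On $\wedge^2\bb6$, each cube root of $1$ is an eigenvalue of $t$ of multiplicity $3$. On $\wedge^3\bb6$, the eigenvalues $\pm\sqrt{-1}$ have multiplicity $4$. Up to duality, the summands of $\n_P$ and their pairs $(a,b)$ are therefore
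\[
\begin{array}{ccccccc}
(\wedge^2\bb6\otimes\bb2)_y & (\wedge^2\bb6)_{2y} & \bb2_{3y} & (\wedge^3\bb6)_x & \bb1_{2x} & (\bb6\otimes\bb2)_{y\pm x} & \bb6_{2y\pm x}\\
(6,5)&(3,3)&(0,1)&(4,3)&(0,1)&(2,2)&(1,1).
\end{array}
\]
So $\sum a=\sum b=19$, and the product in \eqref{eq-ab} is $\frac13\cdot\frac12$.

It remains to obtain $\Sigma$ from a pair $(\sigma,\lambda)$ with $D=2$. The only simply laced root systems of rank at most $8$ with $19$ positive roots are $A_5+A_2+A_1$ and $D_4+A_3+A_1$. The second does not embed in $E_8$, since its discriminant $32$ is not a square. So $\Sigma$ is of type $A_5+A_2+A_1$. Its $A_2$ factor and the roots orthogonal to that factor form a system of type $E_6+A_2$, which is $\Delta_\sigma$ for an element $\sigma$ of order $3$.

Put $\lambda=\rho_\Sigma+\alpha/2$, where $\alpha$ is the positive root of the $A_1$ factor. The roots in $\Delta_\sigma\setminus\Sigma$ are the weights of $\wedge^3\bb6\otimes\bb2$ for the factors $A_5+A_1$ of $\Sigma$, and they pair with $\lambda$ into $\frac12+\Z$. So $\Sigma$ is the system attached to $(\sigma,\lambda)$ in Proposition~\ref{pr-upper}, and $D=2$. Thus \eqref{eq-ab} equals $\ell^{d_C}/3$.

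In each case, any simple submodule of the module given by Proposition~\ref{pr-upper} is as required. \qed

\section{Divisibility and the numbers $\mult(g)$}\label{sec-mult}

\subsection{Pulling back along an orbit map}

The simple modules over $C$ form a finite cover of $C\cap G^0$. The next lemma says that this cover splits after pull back to $\Gad$. For $g\in C$, view the field $\C(\Gad)$ as a $Z$-algebra through the map $a\mapsto aga^{-1}$.

\begin{lemma}\label{le-monodromy}
If there is a simple module of dimension $n$ over $C$, then $\U_\eps\otimes_Z\C(\Gad)$ has a quotient algebra of dimension $n^2$ over $\C(\Gad)$.
\end{lemma}

\begin{proof}
Let $k_0=\C(C)$. By 3) of Proposition~\ref{pr-known}, there is a simple module of dimension $n$ at a general point of $C$. So $\U_\eps\otimes_Zk_0$ has a simple quotient $A$ of dimension $n^2$ over its center $k_1$. It suffices to embed $k_1$ in $\C(\Gad)$ over $k_0$, for then $A\otimes_{k_1}\C(\Gad)$ is the required quotient.

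Let $\partial_i^0$ be the derivation that multiplies elements of degree $\gamma\in Q$ by $\langle\gamma,\alpha_i^\vee\rangle/\ell$. On $Z$, the derivations $\partial_i^+,\partial_i^-,\partial_i^0$ act as $e_i,f_i,[e_i,f_i]$. So they preserve $I\U_\eps$, where $I\subset Z$ is the ideal of $\overline C\cap G^0$. The kernel $\mathfrak P$ of $\U_\eps\to A$ is a minimal prime over $I\U_\eps$, so they preserve $\mathfrak P$ as well \cite[3.3.3]{Di}. They therefore act on the center $S$ of $\U_\eps/\mathfrak P$ and on its fraction field $k_1$. A derivation of $k_0$ extends to $k_1$ in only one way, so this is an action of $\g$.

Let $S'$ be the intersection of $S$ with the image of $\U_\eps^{\mathrm{fin}}$. It contains $\C[\overline C]$, and $S=S'[\delta^{-1}]$. By Lemma~\ref{le-der}, $S'$ is a locally finite $\g$-module, so $G$ acts on the algebra $S'$. A nonzero element of $S$ of degree $\gamma$ commutes with every $K_{2\varpi_i}$. As $2d_{\alpha_i}$ is prime to $\ell$, this forces $\gamma\in\ell Q$. Hence the weights of $G$ on $S'$ lie in $Q$, and the action factors through $\Gad$.

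Choose a finitely generated $\Gad$-stable subalgebra $S''\subset S'$ that contains $\C[\overline C]$ and has fraction field $k_1$. The map $\operatorname{Spec}S''\to\overline C$ is dominant and equivariant, and the two varieties have the same dimension. So some point lies over $g$, and its orbit is dense. The orbit map of that point gives the embedding.
\end{proof}

\subsection{Reduction modulo $p$}

Fix a prime $p\mid\ell$, and write $\ell=p^k\ell'$ with $p\nmid\ell'$. Identify $\C$ with $\overline{\mathbb Q}_p$. Let $\calO$ be its ring of integers, with residue field $\F$. We regard $G$ and $\Gad$ as Chevalley group schemes, and write $\bar g\in G(\F)$ for the reduction of $g\in G(\calO)$.

For a group scheme $S$ of finite type over $\F$, let $\mult(S)$ be the length of its local ring at a generic point. It is a power of $p$, and it equals $1$ exactly when $S$ is smooth. For $g\in G(\F)$, let $\mult(g)=\mult(Z(g))$, where $Z(g)\subset\Gad$ is the scheme-theoretic stabilizer of $g$. Call $g\in C\cap G(\calO)$ \emph{generic} if the class of $\bar g$ has the same dimension as $C$.

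\begin{lemma}\label{le-generic}
1) If the semisimple parts of the elements of $C$ have finite order, then $C$ has a generic element.

2) If $g$ is generic and unipotent, then $g$ and $\bar g$ have the same Springer representation for the trivial local system.
\end{lemma}

\begin{proof}
1) The variety $\overline C$ is defined over a finite extension of $\mathbb Q_p$. Let $\mathcal C$ be its closure in $G$ over the ring of integers of that field. It is flat. It has an integral point, since $\overline C$ contains an element of $H$ of finite order. So its special fiber has dimension $\dim C$. This fiber is stable under conjugation, and the fundamental characters are constant on it. Hence it is a finite union of classes, one of which has dimension $\dim C$. By flatness, a point of that class lifts to some $g\in\mathcal C(\calO)$. By semicontinuity, the class of $g\in\overline C$ has dimension at least $\dim C$, so $g\in C$.

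2) The Springer representation is the span of the classes of the components of the Springer fiber in the homology of the flag variety \cite[2.2]{L3}. The Springer fibers of $g$ and $\bar g$ have the same dimension. A component of the first specializes to an effective cycle on the second, with the same nonzero class. So the two irreducible $W$-modules intersect nontrivially, and they coincide.
\end{proof}

\begin{proposition}\label{pr-frobenius}
Let $g\in C$ be generic, and let $V$ be a simple module over $C$. Then $p^{2kd_C}$ divides $\mult(\bar g)\,(\dim V)^2$.
\end{proposition}

\begin{proof}
Let $n=\dim V$. Let $R\subset\C(\Gad)$ be the local ring of $\Gad$ over $\calO$ at the generic point of the special fiber. It is the valuation ring of the Gauss norm in the coordinates of the big cell, and its residue field is $\kappa=\F(\Gad)$.

Let $\U_\calO$ and $\U_\F$ be the specializations of $\U$ at $q=\eps$ over $\calO$ and $\F$. By 2) of Proposition~\ref{pr-known}, $\U_\calO$ is finite over the central subring $\calO[G^0]$. The class of $\bar g$ meets $G^0$, so the orbit map of $g$ sends $\calO[G^0]$ into $R$. Consider the image of $\U_\calO\otimes_{\calO[G^0]}R$ in the quotient of Lemma~\ref{le-monodromy}. It is finitely generated and torsion free over $R$, hence free of rank $n^2$. Reducing it, we get a module $E$ for $\U_\F\otimes_{\F[G^0]}\kappa$ with $\dim_\kappa E=n^2$.

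The root of unity $\eps$ has the same image in $\F$ as a root of unity $\eps'$ of order $\ell'$. So $\U_\F$ is also a reduction of the specialization at $\eps'$. Therefore the elements $x_\beta^{\ell'}$, $y_\beta^{\ell'}$, $K_{2\ell'\mu}$ are central in $\U_\F$, by 2) of Proposition~\ref{pr-known} if $\ell'>1$ and by 1) if $\ell'=1$. Their $p^k$-th powers are the coordinates on $G^0$, so they generate $\F[G^0]^{1/p^k}$.

Let $\kappa_0\subset\kappa$ be the function field of the class of $\bar g$, and let $\kappa'$ be the compositum of $\kappa$ and $\kappa_0^{1/p^k}$. The ring $\F[G^0]^{1/p^k}\otimes_{\F[G^0]}\kappa$ is local artinian with residue field $\kappa'$, and it acts on $E$. So $[\kappa':\kappa]$ divides $n^2$.

On the other hand, $\kappa_0^{1/p^k}\otimes_{\kappa_0}\kappa$ is local artinian with residue field $\kappa'$, and its dimension over $\kappa$ is $p^{2kd_C}$. Its length does not decrease on extending scalars to the algebraic closure of $\kappa_0$ and localizing. So the length is at most the multiplicity of the geometric generic fiber of the orbit map of $\bar g$, which is $\mult(\bar g)$. Thus $p^{2kd_C}\le\mult(\bar g)\,[\kappa':\kappa]$. All three numbers are powers of $p$, and the proposition follows.
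\end{proof}

\section{Bruhat cells and the numbers $e_C$}\label{sec-bruhat}

\subsection{$\mult(g)$ in terms of $w$}\label{subsec-good}

Let $w\in W$, and let $\Delta^w$ be the set of roots that it fixes. The real reflection representation is the sum of the fixed space of $w$ and of subspaces $V_1,\dots,V_r$ on which $w$ has eigenvalues $e^{\pm\sqrt{-1}\theta_i}$, with $0<\theta_1<\dots<\theta_r\le\pi$. For $\alpha\notin\Delta^w$, let $i(\alpha)$ be the least $i$ such that $\alpha$ is not orthogonal to $V_i$. Define two class functions on $W$:
\[
c(w)=\dim\h^w+|\Delta^w|+\sum_{\alpha\notin\Delta^w}\frac{\theta_{i(\alpha)}}{2\pi},
\qquad f(w)=\bigl|\bigl(Q/(1-w)\Lambda\bigr)_{\mathrm{tors}}\bigr| .
\]

Choose general vectors $v_i\in V_i$ and a general fixed vector $v_{r+1}$. Call $\alpha$ positive if the first nonzero number among the $(\alpha,v_i)$ is positive. After conjugating $w$, we may assume that this positive system is $\Delta^+$. We then say, as in \cite{HN,Du}, that $w$ is in \emph{good position}. In this case $\Delta^w$ is the root system of a standard Levi subgroup. The next lemma is the known convexity property of such elements (cf.\ \cite{S2,Du}). We include its short proof.

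\begin{lemma}\label{le-convex}
Let $w$ be in good position. For $j\ge0$, let $\Delta_j$ be the set of $\alpha\in\Delta^+$ such that one of $w\alpha,\dots,w^j\alpha$ is negative.

1) $\Delta_j=\Delta^+\setminus\Delta^w$ for large $j$, and $w\Delta_j\cap\Delta^+\subset\Delta_{j-1}$ for $j\geq1$.

2) If $\alpha\in\Delta_j$, $\beta\in\Delta_j\cup\Delta^w$ and $\alpha+\beta\in\Delta$, then $\alpha+\beta\in\Delta_j$.

3) $c(w)=\dim\h^w+|\Delta^w|+l(w)$.
\end{lemma}

\begin{proof}
There are additive complex valued functions $z_i$ on $Q$, real if $\theta_i=\pi$, with $(w^j\alpha,v_i)=\operatorname{Re}(e^{\sqrt{-1}j\theta_i}z_i(\alpha))$. For $i=i(\alpha)$ this number is nonzero and has the sign of $w^j\alpha$. So a positive root $\alpha\notin\Delta^w$ has $|\arg z_i(\alpha)|<\pi/2$, and it lies in $\Delta_j$ if and only if $\arg z_i(\alpha)+j\theta_i>\pi/2$. This gives 1).

For 2), suppose first that $\beta\in\Delta^w$ or that $i(\alpha)<i(\beta)$. Then $w^m(\alpha+\beta)$ has the sign of $w^m\alpha$ for all $m$. The case $i(\beta)<i(\alpha)$ is symmetric. If $i(\alpha)=i(\beta)=i$, then $\arg z_i(\alpha+\beta)$ lies between $\arg z_i(\alpha)$ and $\arg z_i(\beta)$.

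For 3), the proportion of the $w$-orbit of $\alpha\notin\Delta^w$ that lies in $\Delta_1$ is $\theta_{i(\alpha)}/2\pi$, and $|\Delta_1|=l(w)$.
\end{proof}

\begin{proposition}\label{pr-cell}
Let $w$ be in good position, and let $g\in G(\F)$ lie in $BwB$. If $\dim Z(g)=c(w)$, then $\mult(g)$ divides $f(w)$.
\end{proposition}

\begin{proof}
All groups in this proof are group schemes over $\F$. We use three facts about a subgroup $S'\subset S$.
\begin{itemize}
\item[(a)] If $\dim S'=\dim S$, then $\mult(S')\le\mult(S)$.
\item[(b)] If $S/S'$ is smooth, then $\mult(S)\le\mult(S')$.
\item[(c)] If $S'$ is smooth and normal, then $\mult(S)=\mult(S/S')$.
\end{itemize}
The first is clear, and the other two hold because $S\to S/S'$ is an $S'$-torsor.

Let $P=LN_P$ be the standard parabolic subgroup whose Levi factor has root system $\Delta^w$. By Lemma~\ref{le-convex}, $\Delta_j$ is the set of roots of a subgroup $N_j\subset N_P$ normalized by $LN_1$. After conjugating by an element of $P$, we have $g=\dot wan$, where $\dot w$ represents $w$, $a\in L$ and $n\in N_1$. It follows that
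\[
gN_jg^{-1}\cap N_P\subset N_{j-1}.
\]
By descending induction on $j$, the centralizer of $g$ in $N_P$ is the trivial group scheme. The weights of the annihilator $\p^\perp\subset\g^*$ of $\p=\operatorname{Lie}P$ are the roots of $N_P$. So the same argument shows that $g$ fixes no nonzero vector of $\p^\perp$.

Let $Y$ be the scheme of all $xP\in G/P$ with $x^{-1}gx\in PwP$. Its tangent space at the base point is the kernel of
\[
\Ad_g^{-1}-1:\ \g/\p\longrightarrow\g/(\p+\Ad_g^{-1}\p).
\]
A linear form that vanishes on the image is a $g$-fixed vector of $\p^\perp$. So the map is onto, and its kernel has dimension $l(w)$. Let $S\subset Z(g)$ be the stabilizer of the base point. Then $Z(g)/S$ is a subscheme of $Y$, so its tangent space has dimension at most $l(w)$.

The element $\dot w$ normalizes $L$. Hence projection to $L$ maps the centralizer $Z_P(g)$ into $Z_L(\dot wa)$, and we have seen that the kernel is trivial. So $S$ embeds in the quotient $S_1$ of $Z_L(\dot wa)$ by the center of $G$. Since $\dot wa$ acts on $L/[L,L]$ by $w$, one has $\dim S_1\le|\Delta^w|+\dim\h^w$, with equality only if $\dot wa$ centralizes $[L,L]$. By 3) of Lemma~\ref{le-convex},
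\[
\dim Z(g)\le l(w)+\dim S\le l(w)+\dim S_1\le c(w).
\]
By hypothesis, all of these are equalities. So $Z(g)/S$ is smooth and $\dim S=\dim S_1$. By (b) and (a), $\mult(g)\le\mult(S_1)$.

Moreover $\dot wa$ centralizes $[L,L]$ and acts by $w$ on the center of $L$. Also $w$ fixes the maximal torus $H\cap[L,L]$ of $[L,L]$ pointwise. Hence $Z_L(\dot wa)=[L,L]\,H^w$. The image of $H^w$ in $\Gad$ is diagonalizable with character group $Q/(1-w)\Lambda$. So the quotient of $S_1$ by the image of $[L,L]$ is diagonalizable, and its character group is a subgroup of $Q/(1-w)\Lambda$. By (c), $\mult(S_1)$ is at most the $p$-part of $f(w)$.
\end{proof}

\subsection{The map $\Psi$}

We recall results of Lusztig and of C. Duan.

\begin{proposition}\label{pr-Psi}
Over any algebraically closed field there is a map $\Psi$ from unipotent classes of $G$ to conjugacy classes of $W$ with the following properties.

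1) $C$ meets $BwB$ for every minimal length element $w$ of $\Psi(C)$.

2) Unipotent classes in characteristics $0$ and $p$ with the same Springer representation have the same image under $\Psi$.

3) $\dim G-\dim C=c(w)$ for $w\in\Psi(C)$.
\end{proposition}

For 1) and 2), see \cite[Theorem 0.4]{L1}, \cite[Theorems 0.2 and 0.4]{L2} and \cite[\S4]{L3}. Part 3) is the codimension formula of \cite{Du}. For characteristic $0$, see also \cite{S2,Y}.

\begin{corollary}\label{co-mult}
If $u\in G(\F)$ is unipotent with class $C$, then $\mult(u)$ divides $f(\Psi(C))$.
\end{corollary}

\begin{proof}
Let $w\in\Psi(C)$ be in good position. There is an ascent to $w$ from a minimal length element of its class \cite[Theorem 3.2.9]{GP}. The property of meeting a Bruhat cell is preserved under ascents (\cite[Proposition 3.4]{EG}; see also \cite[\S2.2]{CLT}). So $C$ meets $BwB$, and Proposition~\ref{pr-cell} applies.
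\end{proof}

\begin{lemma}\label{le-f}
Let $p$ be an odd prime, with $p\neq3$ in type $G_2$.

1) For every $w\in W$, the $p$-part of $f(w)$ divides $e_G^2$.

2) For every unipotent class $C$ of the complex group $G$, the numbers $f(\Psi(C))$ and $e_C^2$ have the same $p$-part.
\end{lemma}

\begin{proof}
We may assume that $w$ is elliptic in a standard parabolic subgroup $W_J$. Let $\Lambda_J$ and $Q_J$ be the weight and root lattices of $W_J$. Since $Q_J$ is a direct summand of $Q$ and $(1-w)\Lambda=(1-w)\Lambda_J$, one has
\[
f(w)=\det\bigl((1-w)|_{Q_J}\bigr)\big/[\Lambda_J:Q_J].
\]
This is multiplicative over the components of $J$. A component of type $A$ contributes $1$, one of type $B$, $C$ or $D$ contributes a power of $2$, and one of type $G_2$ contributes $1$, $3$ or $4$. By the characteristic polynomials in \cite{Car}, the odd part is $1$ for all elliptic classes of the remaining types, except for the following.
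\begin{itemize}
\item It is $9$ for $A_2+\tilde A_2$ in $F_4$, for $3A_2$ in $E_6$, and for $A_5+A_2$ in $E_7$.
\item In $E_8$, it is $9$ for $A_5+A_2+A_1$, $E_6(a_2)+A_2$, $A_8$ and $E_6+A_2$. It is $81$ for $4A_2$ and $25$ for $2A_4$.
\end{itemize}
This gives 1). It also shows that $p$ can divide $f(w)$ only for the classes in the last column of Table~\ref{ta-classes}, and for $3A_2+A_1$ and $A_5+A_2$ in $E_8$. By the tables in \cite[\S2]{L2}, these last two are not in the image of $\Psi$, and the others correspond to unipotent classes as in Table~\ref{ta-classes}. This gives 2).
\end{proof}

\subsection{The main theorem and its consequences}

\begin{theorem}\label{th-main}
Let $C$ be a unipotent class of $G$.

1) $\ell^{d_C}$ divides $e_C\dim V$ for every module $V$ over $C$.

2) If $\gcd(\ell,e_C)>1$, there is a simple module over $C$ of dimension exactly $\ell^{d_C}/e_C$.

In particular, the De Concini-Kac-Procesi conjecture holds for $C$ if and only if $\gcd(\ell,e_C)=1$.
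\end{theorem}

\begin{proof}
1) We may assume that $V$ is simple. Let $p^k$ be the exact power of a prime $p$ dividing $\ell$, and choose a generic $g\in C$. By Lemma~\ref{le-generic} and Proposition~\ref{pr-Psi}, the class of $\bar g$ has the same image under $\Psi$ as $C$. By Corollary~\ref{co-mult} and Lemma~\ref{le-f}, $\mult(\bar g)$ divides $e_C^2$. By Proposition~\ref{pr-frobenius}, $p^{kd_C}$ divides $e_C\dim V$.

2) For the seven classes of Theorem~\ref{th-examples}, combine that theorem with 1). Now induce the class $2A_2+A_1$ from $E_6$ to $E_7$, and from $E_7$, $E_6+A_1$ and $E_6$ to $E_8$. (In $E_6+A_1$ the class is taken inside the factor $E_6$.) The induced classes $C$ have dimensions $108$, $204$, $220$ and $222$. If $3\mid\ell$, then by Lemma~\ref{le-ind} each carries a module of dimension $\ell^{d_C}/3$. By 1) they appear in Table~\ref{ta-classes}, so they are its four remaining classes. By 1) again, these modules are simple.
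\end{proof}

\begin{theorem}\label{th-all}
For every conjugacy class $C$ of $G$ and every module $V$ over $C$, the number $\ell^{d_C}$ divides $e_G\dim V$. No smaller positive integer than $e_G$ has this property for all $\ell$, $C$ and $V$.
\end{theorem}

\begin{proof}
The last statement follows from 2) of Theorem~\ref{th-main}. For the first, let $V$ be simple, and let $su\in C$ be a Jordan decomposition with $s\in H$.

Let $L$ be the smallest Levi subgroup containing $G_s$. We may take it to be standard. By the reduction theorem of De Concini and Kac \cite{DK2} (see also \cite{CS}), $\dim V=\ell^{\dim N_P}\dim V'$. Here $V'$ is a simple module over the $L$-class of $su$, for the subalgebra generated by all $K_\mu$ and by the $E_i,F_i$ belonging to $L$. That $L$-class has dimension $\dim C-2\dim N_P$.

The $K_\mu$ with $\mu$ orthogonal to the roots of $L$ act on $V'$ by scalars. Rescaling all the $K_\mu$ by a character of $\Lambda$ that is trivial on these roots, we can make the scalars $1$. This only translates the class by a central element of $L$, and it makes $V'$ a module for the quantum group of $[L,L]$. So we may work in $[L,L]$, which we rename $G$, and assume that $G_s$ is semisimple. We keep $e_G$ for the constant of the original group.

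Now $s$ has finite order. Fix $p\mid\ell$ and a generic $g\in C$, and let $\bar g=tu'$ be the Jordan decomposition in $G(\F)$. We may assume that $t=\bar s$, so $G_t$ is semisimple. In each simple factor of $G$, the element $t$ then corresponds to a vertex of the fundamental alcove, and the index of $\Z\Delta_t$ in $Q$ is the order of $t$ in the adjoint group. So this index is prime to $p$. The same holds for the coroot lattices, because the $d_\beta$ are prime to $p$. Hence the simply connected cover of $G_t$ is \'etale, and so is the map from the image of $G_t$ in $\Gad$ to the adjoint group of $G_t$.

Since $t$ and $u'$ are powers of $\bar g$, it follows that $\mult(\bar g)$ equals the multiplicity of the unipotent lift of $u'$ to the simply connected cover of $G_t$. That group has at most one exceptional simple factor, and the constant of this factor divides $e_G$. By Corollary~\ref{co-mult} and 1) of Lemma~\ref{le-f}, applied to each factor, $\mult(\bar g)$ divides $e_G^2$. Proposition~\ref{pr-frobenius} completes the proof.
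\end{proof}

Combining Theorem~\ref{th-all} with Corollary~\ref{co-false} gives the exact range of the conjecture.

\begin{corollary}
The De Concini-Kac-Procesi conjecture holds for all conjugacy classes of $G$ if and only if $\ell$ is good.
\end{corollary}

\end{document}
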